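\documentclass[10pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathsf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\nS}{\nabla_{\!\Sigma}}
\renewcommand{\phi}{\varphi}

\numberwithin{equation}{section}

\begin{document}

\title{\bf On an isoperimetric problem with a competing non-local
  term: balls, shells and non-existence in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We study the sum of the perimeter and the repulsive energy with
  kernel $|x-y|^{-\alpha}$ among subsets of $\R^n$ of given mass. It
  has been conjectured that balls are the only minimizers up to the
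  mass at which fission into two equal balls becomes favorable, and
  that no minimizer exists beyond it. We show that both halves of this
  conjecture are false for the Coulomb kernel when $n\ge15$, and for
  $\alpha$ close to $n$ when $n\ge12$. In all sufficiently high
  dimensions we decide the conjecture in the whole range
  $0<\alpha<n$: it holds if and only if $\alpha$ is below a critical
  exponent $\alpha_c(n)=2\log_2n+\log_2\log_2n+O(1)$. In these
  dimensions we also classify the minimizers for all masses when
  $\alpha\le n^{1/5}$. They are balls up to a first threshold and
  spherical shells up to a second one, and they cease to exist
  afterwards. This gives non-existence for large masses far beyond the
  range $\alpha\le2$.
\end{abstract}

\section{Introduction}

This paper is concerned with the minimizers of the energy
\begin{align}\label{E}
  E(F)=P(F)+V(F),\qquad V(F)=\int_F\int_F\frac{dx\,dy}{|x-y|^\alpha},
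\end{align}
where $F\subset\R^n$ has finite perimeter $P(F)$, $n\ge2$ and
$\alpha\in(0,n)$. The mass of $F$ is fixed,
\begin{align}\label{mass}
  |F|=m\in(0,\infty).
\end{align}
For $n=3$ and $\alpha=1$ this is Gamow's liquid drop model of the
nucleus. The ball is the best set for the first term in \eqref{E} and
the worst for the second, and the relative weight of the second term
grows with $m$.

\medskip

Kn\"upfer and Muratov \cite{KM} proved that minimizers exist for small
masses, that they are then balls if $n\le7$ and $\alpha<n-1$, and that
they fail to exist for large masses if $\alpha<2$ (see also
\cite{LO,FKN} for the physical case). The restrictions in the second
result were removed in \cite{Julin,BC,FFMMM}. A natural candidate for
the threshold in all three results is the {\em fission mass} $m_*$, at
which one ball has the same energy as two infinitely distant balls of
half the mass. This leads to the following statement:
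\begin{equation}\tag{C}\label{C}
  \begin{minipage}{0.82\textwidth}\em
    For $m\le m_*$ the ball is the unique minimizer, up to
    translations, and for $m>m_*$ there is no minimizer.
  \end{minipage}
\end{equation}
It was conjectured for the physical case in \cite{CP}; for general $n$
and $\alpha$ see \cite{FN,MPR}. Frank \cite[Problems 2.1 and
2.2]{Frank} asked for which pairs $(n,\alpha)$ this picture is correct
and, as did the authors of \cite{KM}, whether non-existence for large
masses persists for $\alpha>2$.

\medskip

Bonacini and Cristoferi \cite{BC} confirmed the picture for $\alpha$
sufficiently small, depending on $n$. Frank and Nam \cite{FN} proved
existence for $m\le m_*$ in all cases, and non-existence for large
masses when $\alpha\le2$. Recently Chodosh and Gianocca \cite{CG}
proved \eqref{C} for $(n,\alpha)=(3,1)$. Subsequent preprints treat
the pairs $(2,1)$ \cite{LW} and $(4,2)$ \cite{GZ}, and all $\alpha$ in
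three dimensions \cite{DL}. To our knowledge, no minimizer other than
a ball was known for any $n$ and $\alpha$, and non-existence for large
masses was not known for any pair with $n\ge4$ and $\alpha>2$; see
\cite{MPR} for partial results.

\medskip

We show that in high dimensions a second mechanism competes with
fission. The potential at the center of a ball is then much larger
than its average, and it pays to open a cavity. This disproves
\eqref{C} for suitable $\alpha$ in every dimension $n\ge12$. For large
$n$ we prove that it is the only obstruction: \eqref{C} holds exactly
when the ball of mass $m_*$ is better than every spherical shell. In
the range $\alpha\le n^{1/5}$, which contains the transition, we show
that all minimizers are balls or shells and we locate the threshold for
their existence. Hollow drops have long been discussed in nuclear
physics \cite{Wong}, and removing a ball is used in \cite{MPR} to bound
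the thickness of hypothetical large minimizers. The point here is that
hollow drops can be global minimizers.

\medskip

Our positive results require $n\ge n_0$, where $n_0$ is a universal
constant that we have not computed. The exponent $1/5$ comes from the
method. We do not settle non-existence for large masses when
$\alpha>2$ and either $4\le n<n_0$, or $n\ge n_0$ and
$\alpha>n^{1/5}$.

\medskip

The plan of the paper is the following. Sec.~\ref{s-not} fixes the
notation and recalls the known facts that we use. The main results and
the ideas behind them are in Sec.~\ref{s-main}, and Sec.~\ref{s-bas}
contains two preparatory lemmas. In Sec.~\ref{s-shell} we prove that
non-spherical minimizers exist (Theorem~\ref{thm-counter}). In
Secs.~\ref{s-non} and \ref{s-rad} we prove that in high dimensions
minimizers have bounded mass and are radially symmetric. In
Sec.~\ref{s-crit} we find the critical masses and the critical exponent
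(Theorems~\ref{thm-class} and \ref{thm-crit}).

\section{Notation and known results}\label{s-not}

\paragraph{The variational model:}
We put $s:=n-\alpha$ and let $e(m)$ be the infimum of \eqref{E} under
\eqref{mass}. Sets that differ by a null set are identified. The ball
of radius $r$ about the origin is $B_r$, with $\omega_n=|B_1|$, and
$B^m$ is a ball of mass $m$. A {\em shell} is a translate of
$B_R\setminus B_{\rho R}$ with {\em ratio} $\rho\in(0,1)$. Multiplying
the mass of a set by $t$ through a dilation multiplies $P$ by
$t^{1-1/n}$ and $V$ by $t^{1+s/n}$. Hence
\begin{align}\label{tau}
  \tau(m):=\frac{V(B^m)}{P(B^m)}
  =\tau_*\Big(\frac m{m_*}\Big)^{\frac{s+1}n},\qquad
  \tau_*:=\frac{2^{1/n}-1}{1-2^{-s/n}}\ \ge\ \frac1s .
\end{align}
We write $K(z)=|z|^{-\alpha}$ for the kernel and $v_F=K*\chi_F$ for the
potential of $F$. For a bounded function $f$ with compact support, the
quantity $V(f)=\int f\,K*f$ is positive unless $f=0$. Balls maximize
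$V$ at fixed mass \cite{LL}. Together with the isoperimetric theorem,
this shows that {\em if the ball is a minimizer at some mass, then it
  is the unique minimizer at every smaller mass}. The function $e$ is
continuous, by scaling, and subadditive, since sets can be placed far
apart. We use the existence of generalized minimizers in the following
form.

\begin{proposition}[\cite{NP}]\label{p-gen}
  For every $m>0$ there are finitely many masses $m_i>0$, each admitting
  a minimizer, with $\sum m_i=m$ and $\sum e(m_i)=e(m)$.
\end{proposition}

\paragraph{Regularity and stability:}
For a minimizer $\Omega$ we write $\Sigma=\partial\Omega$ and
$v=v_\Omega$. We denote by $\sigma$ the $(n-1)$-dimensional Hausdorff
measure, by $\nu$ the outer normal, by $\II=\nS\nu$ the second
fundamental form and by $H$ its trace.

\begin{proposition}[\cite{BC,Maggi}]\label{p-reg}
  Let $\alpha<n-2$. A minimizer $\Omega$ can be taken open and bounded,
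  with $\Sigma$ of class $C^3$ outside a closed set of Hausdorff
  dimension at most $n-8$. Points at which a ball touches $\Omega$ from
  outside are regular. On the regular part,
  \begin{align}\label{EL}
    H+2v=\lambda,\qquad
    n|\Omega|\lambda=(n-1)P(\Omega)+(n+s)V(\Omega).
  \end{align}
  Moreover $\II\in L^2(\Sigma)$, and all bounded $\phi\in H^1(\Sigma)$
  with $\int_\Sigma\phi=0$ satisfy
  \begin{align}\label{second}
    \int_\Sigma\big(|\nS\phi|^2-|\II|^2\phi^2
    +2\phi^2\partial_\nu v\big)
    +2\int_\Sigma\int_\Sigma K(x-y)\phi(x)\phi(y)\ge0 .
  \end{align}
\end{proposition}

The singular set is handled in the usual way. A minimizing cone
contained in a half-space is a half-space, which gives the claim on
touching points. There are cutoffs $\chi_j\to1$, compactly supported in
the regular part, with $\int_\Sigma|\nS\chi_j|^2\to0$ \cite{SZ}.
Testing \eqref{second} with $\chi_j$, corrected by a multiple of a
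fixed function to have mean zero, gives $\II\in L^2$. The same cutoffs
then extend \eqref{second} to the stated class, and justify the
divergence theorem on $\Sigma$ for tangent fields in $L^2$ with
integrable divergence.

\paragraph{Entropy:}
The Gibbs inequality states that
$-\int\pi\log\pi\le-\int\pi\log f+\log\int f$ for a probability density
$\pi$ and any $f\ge0$. Let $X$ be a bounded random vector, $N$ an
independent standard Gaussian vector and $Y=X+u^{-1/2}N$. By
\cite{GSV}, the mutual information of $X$ and $Y$ satisfies
\begin{align}\label{immse}
  \frac d{du}I(X;Y)=\frac12M(u),\qquad
  M(u):=\EE\,\big|X-\EE[X|Y]\big|^2,
\end{align}
and $M$ is nonincreasing.

\paragraph{Other notations:}
The constants $C,c>0$ are universal. In particular, they depend neither
on $n$ nor on $\alpha$. The symbol $o(1)$ refers to $n\to\infty$ and is
uniform in all other parameters. We put
\[
  \delta:=n^{-2/9}.
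\]
For $\alpha\le n^{1/5}$ we will often use that
\begin{align}\label{scales}
  (1+\alpha)\,\delta\log n\to0,\qquad
  \delta^{-2}\ll\sqrt n\ll n\delta^2,\qquad n\tau_*\to2\log2 .
\end{align}

\section{Main results}\label{s-main}

Below, $n_0$ is a sufficiently large universal constant. Our first
result says that the ball can lose its minimality before $m_*$, and
that minimizers can survive after $m_*$.

\begin{theorem}[Non-spherical minimizers]\label{thm-counter}
  Assume one of the following:
  \begin{itemize}
  \item[(i)] $n\ge15$ and $\alpha=n-2$;
  \item[(ii)] $n\ge12$ and $\alpha$ is sufficiently close to $n$,
    depending on $n$;
  \item[(iii)] $n\ge n_0$ and $n^{1/5}\le\alpha<n$.
  \end{itemize}
  Then for every $m$ in an open interval containing $m_*$ minimizers
  exist, and none of them is a ball.
\end{theorem}

The proof is an explicit comparison with a shell. Existence beyond
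$m_*$ follows because the argument of Frank and Nam \cite{FN} has room
to spare as soon as the ball is not optimal. Our second result
describes the minimizers for all masses.

\begin{theorem}[Classification of minimizers]\label{thm-class}
  Let $n\ge n_0$ and $0<\alpha\le n^{1/5}$. There are masses
  \[
    0<m_0\le m_*\le m_1\le(1+e^{-\sqrt n})\,m_*
  \]
  such that a minimizer exists if and only if $m\le m_1$. Every
  minimizer is a ball or a shell. It is a ball if $m<m_0$, and a shell
  if $m_0<m\le m_1$.
\end{theorem}

For $\alpha>2$, cutting by hyperplanes as in \cite{KM,FKN,FN} does not
by itself exclude long thin drops. We use instead the one-sided bound
$H\le\lambda$, which controls the distance function from $\Omega$. An
entropy estimate first finds a portion of $\Omega$ which is essentially
as concentrated as a single ball. A logarithmic Sobolev inequality then
shows that this portion is attached to the rest through an
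exponentially thin neck. Repulsion breaks such a neck, so the mass is
bounded. Finally, most pairs of points in the drop are at almost the
same distance. The kernel therefore acts almost as a constant, and the
second variation forces radial symmetry.

\medskip

The last result identifies the exponents for which \eqref{C} is true.

\begin{theorem}[Critical exponent]\label{thm-crit}
  For every $n\ge n_0$ there is $\alpha_c(n)$ such that, for
  $\alpha\in(0,n)$, statement \eqref{C} holds if and only if
  $\alpha<\alpha_c(n)$. It satisfies
  \begin{align}\label{alphac}
    \alpha_c(n)=2\log_2n+\log_2\log_2n
    +\log_2\frac{e}{8(\log2)^2}+o(1).
  \end{align}
  For $\alpha=\alpha_c(n)$ we still have $m_0=m_1=m_*$, but both a ball
  and a shell are minimizers at $m_*$. For all
  $\alpha\in(\alpha_c(n),n)$ the conclusion of
  Theorem~\ref{thm-counter} holds. If $\alpha_c(n)<\alpha\le n^{1/5}$,
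  then $m_0<m_*<m_1$ and
  \begin{align}\label{m0}
    \frac{m_0}{m_*}=(1+o(1))\,
    \frac{n\sqrt{e\alpha}}{4\log2}\;2^{-\alpha/2}.
  \end{align}
\end{theorem}

In particular, for each fixed $\alpha>0$ the three theorems of
\cite{KM} on existence, shape and non-existence hold with the common
sharp threshold $m_*$ in all sufficiently high dimensions.

\section{Some basic estimates}\label{s-bas}

The first lemma is the argument of \cite{FN}, recorded in a form that
remains useful for $m>m_*$.

\begin{lemma}[Existence criterion]\label{l-exist}
  If $e(m)<(1+\tau_*)P(B^m)$, then a minimizer of mass $m$ exists. This
  applies in particular to all $m<m_*$.
\end{lemma}

\begin{proof}
  For $t\in[0,1]$ put $f_1(t)=t^{1-1/n}+(1-t)^{1-1/n}-1$ and
  $f_2(t)=1-t^{1+s/n}-(1-t)^{1+s/n}$. We claim that
  $f:=f_1-\tau_*f_2\ge0$. We have $f(0)=f(\frac12)=f'(\frac12)=0$. With
  $\pi_k(t)=t^{-k}+(1-t)^{-k}$, the sign of $f''$ is that of
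  $\pi_{1-s/n}/\pi_{1+1/n}$ minus a constant. For $t<\frac12$ and $k>0$,
  the quantity $-(\log\pi_k)'$ is $k$ times a weighted mean of $1/t$ and
  $-1/(1-t)$, and this mean is positive and increasing in $k$. So the
  quotient increases, and $f$ is first concave and then convex on
  $(0,\frac12)$. The claim follows.

  Dilating a set of mass $tm$ to mass $m$ and using the isoperimetric
  inequality, we get
  \[
    e(tm)\ge t^{1+s/n}e(m)+(t^{1-1/n}-t^{1+s/n})P(B^m).
  \]
  If there is no minimizer, Proposition~\ref{p-gen} gives $t\in(0,1)$
  with $e(m)\ge e(tm)+e((1-t)m)$. Hence
  $f_2(t)e(m)\ge(f_1(t)+f_2(t))P(B^m)$, and so
  $e(m)\ge(1+\tau_*)P(B^m)$.
\end{proof}

Since $E(B^{m_*})=(1+\tau_*)P(B^{m_*})$ and $e$ is continuous, we obtain

\begin{corollary}\label{c-exist}
  If the ball is not a minimizer at $m_*$, then the conclusion of
  Theorem~\ref{thm-counter} holds.
\end{corollary}

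Let $b(\rho)$ be the mean of $|x-y|^{-\alpha}$ over $B_\rho\times B_1$,
for $0<\rho\le1$, and put
\[
  A(\rho):=b(\rho)/b(1).
\]

\begin{lemma}[Potential of the ball]\label{l-ball}
  We have
  \begin{gather}
    b(\rho)=\frac ns\,{}_2F_1\Big(\frac\alpha2,-\frac s2;
    \frac n2+1;\rho^2\Big),\qquad
    b(1)=\frac ns\,\frac{2^s\,\Gamma(\frac{s+1}2)\Gamma(\frac n2+1)}
    {\sqrt\pi\,\Gamma(\frac{n+s}2+1)},\label{hyper}\\
    A(\rho)\ge\Big((1-\rho^2)\frac{2n+s+4}{4s+8}\Big)^{s/2},
    \label{A1}\\
    A(\rho)\ge\frac14\Big(\frac4{3(1+\rho^2)}\Big)^{\alpha/2}
    \quad\text{if }\alpha\le n/2,\label{A2}\\
    b(\rho)=(1+o(1))(1+\rho^2)^{-\alpha/2}
    \quad\text{if }\alpha\le n^{1/5}.\label{A3}
  \end{gather}
\end{lemma}

\begin{proof}
  The mean of $|x-y|^{-\alpha}$ over the sphere $|y|=r>|x|$ is given by
  the classical expression
  $r^{-\alpha}{}_2F_1(\frac\alpha2,1-\frac s2;\frac n2;|x|^2/r^2)$. For
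  $s<2$ and $|x|<1$ we insert it into
  $v_{B_1}(x)-v_{B_1}(0)=-\int_{|y|>1}(|x-y|^{-\alpha}-|y|^{-\alpha})dy$,
  where the integral is taken sphere by sphere. This gives
  \[
    v_{B_1}(x)=\frac{n\omega_n}s\,{}_2F_1\Big(\frac\alpha2,-\frac s2;
    \frac n2;|x|^2\Big),
  \]
  which extends to all $s$ by analyticity. Averaging over $B_\rho$ and
  using Gauss's summation formula yields \eqref{hyper}.

  Let $U(s)=sb(1)/n$, so that $U(0)=U(n)=1$. The function
  $\Gamma'(x)/\Gamma(x)-\log x$ is increasing and lies in $[-1/x,0]$.
  Therefore
  \[
    L(s)-\frac1{s+1}\le(\log U)'(s)\le L(s)
    :=\frac12\log\frac{4(s+1)}{n+s+2}.
  \]
  Since $L$ is concave, $\log U(s)\le sL(s/2)$. On the other hand,
  $sv_{B_1}(x)/(n\omega_n)$ is the mean of $\ell(\theta)^s$ over all
  directions $\theta$, where $\ell(\theta)$ is the distance from $x$ to
  $\partial B_1$ along $\theta$. As $\ell(\theta)\ell(-\theta)=1-|x|^2$,
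  we get $sb(\rho)/n\ge(1-\rho^2)^{s/2}$, and \eqref{A1} follows. On
  $[n/2,n]$ we have $L\ge\frac12\log\frac43$, and integrating from $s$
  to $n$ gives $b(1)\le4(3/4)^{\alpha/2}$. Jensen's inequality gives
  $b(\rho)\ge(1+\rho^2)^{-\alpha/2}$, whence \eqref{A2}.

  Finally, let $X,Y$ be independent and uniform in $B_1$. Outside an
  event of probability $Ce^{-cn\delta^2}$ we have
  $|\rho X-Y|^2=1+\rho^2+O(\delta)$. Also
  $\EE|\rho X-Y|^{-2\alpha}\le\EE|Y|^{-2\alpha}\le2$ for large $n$. Now
  \eqref{A3} follows from the Cauchy--Schwarz inequality and
  \eqref{scales}.
\end{proof}

\section{Existence of non-spherical minimizers}\label{s-shell}

Put $q=\rho^n$. Then $V(B_1\setminus B_\rho)
=(1-2qA(\rho)+q\rho^s)V(B_1)$. By scaling, the shell of mass $m$ and
ratio $\rho$ has energy $P(B^m)(p_\rho+\tau(m)w_\rho)$, where
\begin{align}\label{pw}
  p_\rho=\frac{1+q/\rho}{(1-q)^{1-1/n}},\qquad
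  w_\rho=\frac{1-2qA(\rho)+q\rho^s}{(1-q)^{1+s/n}}.
\end{align}
The ball corresponds to $p_0=w_0=1$.

\begin{lemma}[Non-optimality of the ball]\label{l-shell}
  Let $\tau>0$ and $\rho\in(0,1)$. Then $p_\rho+\tau w_\rho<1+\tau$,
  provided that
  \begin{align}\label{crit}
    \tau\Big(2A(\rho)-1-\rho^s-\frac sn\Big)\ge1+\frac1\rho-\frac1n .
  \end{align}
\end{lemma}

\begin{proof}
  Let $q'=q/(1-q)$ and $D=2A(\rho)-1-\rho^s>0$. Since
  $(1-q)^{1/n}<1-q/n$ and $q(1+q')=q'$,
  \begin{align*}
    p_\rho&=\big(1+q'(1+1/\rho)\big)(1-q)^{1/n}<1+q'(1+1/\rho-1/n),\\
    w_\rho&=(1-q'D)(1+q')^{s/n}\le1-q'(D-s/n).\qedhere
  \end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-counter}]
  By Corollary~\ref{c-exist} it suffices to verify \eqref{crit} with
  $\tau=\tau_*$ for some $\rho$.

  (i) For $s=2$, \eqref{hyper} gives $4A(\rho)=n+2-(n-2)\rho^2$. With
  $\rho=\frac12$, condition \eqref{crit} reads
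  \begin{align}\label{coul}
    \tau\Big(\frac{3n}8-\frac2n\Big)\ge3-\frac1n .
  \end{align}
  With $x=2^{1/n}$ we have
  $\tau_*=x^2/(1+x)\ge\frac12+\frac34(x-1)\ge\frac12+0.519/n$. It is
  therefore enough that $3n/16+0.194-1.038/n^2\ge3$, which holds for
  $n\ge15$.

  (ii) By \eqref{hyper}, as $s\to0$ the left side of \eqref{crit} tends
  to
  \begin{align}\label{lim}
    \frac{n(2^{1/n}-1)}{\log2}\Big(\mathrm H_{n/2}
    -\sum_{k\ge1}\frac{n\rho^{2k}}{k(n+2k)}-\log\rho-\frac1n\Big),
  \end{align}
  where $\mathrm H_x=\sum_{k\ge1}(\frac1k-\frac1{k+x})$ is the harmonic
  number. The first factor exceeds $1+0.346/n$. Take $\rho=0.56$, so
  that $-\log\rho>0.579$ and the right side of \eqref{crit} is less than
  $2.786-1/n$. The sum in \eqref{lim} is less than $0.315$ for $n=12$,
  and less than $-\log(1-\rho^2)<0.377$ for all $n$. Moreover
  $\mathrm H_6=2.45$, $\mathrm H_{13/2}>2.523$ and $\mathrm H_7>2.592$.
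  Thus \eqref{lim} exceeds $2.706$ for $n=12$, exceeds $2.718$ for
  $n=13$, and exceeds $2.794-1/n$ for $n\ge14$. In each case it is
  larger than $2.786-1/n$.

  (iii) Take $\rho=\frac13$. Since $\tau_*\ge1/s$, it is enough that
  $A\ge1+3s$. For large $n$, \eqref{A1} gives $A\ge(\sqrt n/3)^{s/2}$ if
  $s\le\sqrt n$, and $A\ge1.1^{s/2}$ if $\sqrt n\le s\le n/2$. For
  $n^{1/5}\le\alpha\le n/2$, \eqref{A2} gives
  $A\ge\frac14(6/5)^{\alpha/2}$. Each of these bounds suffices for large
  $n$.
\end{proof}

We note that \eqref{coul} holds with $\tau=\frac12$ for $n\ge16$. Then
$2p_{1/2}+w_{1/2}<3$, so that $p_{1/2}^2w_{1/2}<1$. In these dimensions
balls are therefore not extremal in the Coulomb case
$P(F)^2V(F)\ge c_n|F|^3$ of the interpolation inequality of \cite{KM},
in contrast with dimensions three and four \cite{CG,GZ}.

\section{Non-existence for large masses}\label{s-non}

In this section and the next, $n$ is large, $\alpha\le n^{1/5}$, and
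$\Omega$ is a minimizer of mass $m\ge2^{-\alpha}m_*$. We change the
normalization for these two sections. We divide Lebesgue measure and
$\sigma$ by $\omega_n$, so that
\[
  |B_r|=r^n,\qquad P(B_r)=nr^{n-1},\qquad P(F)\ge n|F|^{1-1/n}.
\]
We also choose the unit of length so that the mass $\min\{m,m_*\}$
corresponds to the volume $e^{10}$. Up to a constant factor the energy
is again $E=P+V$, where $V$ and the potentials are now formed with
\[
  K(z)=\kappa\,(\sqrt2/|z|)^{\alpha}
\]
for some $\kappa>0$. Proposition~\ref{p-reg} is unchanged. We write
$\mu=|\Omega|\ge e^{10}$.

\begin{lemma}[A priori bounds]\label{l-apriori}
  We have $c\,4^{-\alpha}\le\kappa\le C$, $P(\Omega)\le n\mu$,
  $V(\Omega)\le\min\{2,C\kappa\}\mu$ and $H\le\lambda\le n-1$.
\end{lemma}

\begin{proof}
  Computing $V/P$ for the ball of volume $e^{10}$ by \eqref{A3}, we find
  $\kappa=(1+o(1))e^{-10}n\tau(\min\{m,m_*\})$. This gives the bounds on
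  $\kappa$, and $\kappa\ge c$ if $m\ge m_*$. Comparison with distant
  equal balls of volume in $[e^{10}/2,e^{10}]$ gives
  \[
    E(\Omega)\le(1+\tau_*)ne^{-9/n}\mu\le(n-6)\mu .
  \]
  Comparison with two distant copies of $2^{-1/n}\Omega$ gives
  $V(\Omega)\le\tau_*P(\Omega)\le2\mu$. If $m<m_*$, then $\mu=e^{10}$
  and $V(\Omega)\le C\kappa$, because balls maximize $V$. Finally,
  $\lambda\mu\le E(\Omega)+V(\Omega)$ by \eqref{EL}.
\end{proof}

The next lemma contains the cutting and removal comparisons of
\cite{KM}, with attention to the dependence on $n$.

\begin{lemma}[Cutting]\label{l-cut}
  Let $\psi$ be Lipschitz, $F=\Omega\cap\{\psi<r\}$ and
  $a(r)=\sigma(\Omega\cap\{\psi=r\})$. For a.e.\ $r$,
  \begin{gather}
    \int_F\int_{\Omega\setminus F}K(x-y)\,dx\,dy\le a(r),\label{cut}\\
    \sigma(\Sigma\cap\{\psi<r\})\le(n+6)|F|+a(r)
    \quad\text{if }|F|\le\mu/2.\label{remove}
  \end{gather}
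  Moreover, every Lipschitz function $f\ge0$ satisfies
  \begin{align}\label{trace}
    \int_\Sigma f\le\int_\Omega(2nf+|\nabla f|).
  \end{align}
\end{lemma}

\begin{proof}
  For a.e.\ $r$ we have $P(F)\le\sigma(\Sigma\cap\{\psi<r\})+a(r)$ and
  $P(\Omega\setminus F)\le\sigma(\Sigma\cap\{\psi>r\})+a(r)$. So
  \eqref{cut} follows from $E(\Omega)\le E(F)+E(\Omega\setminus F)$. Let
  $t=|F|/\mu\le\frac12$. Dilating $\Omega\setminus F$ to volume $\mu$
  gives $(1-t)E(\Omega)\le P(\Omega\setminus F)+V(\Omega)/(1-t)$. Hence
  \[
    P(\Omega)-P(\Omega\setminus F)\le t\,(P(\Omega)+3V(\Omega))
    \le(n+6)|F|,
  \]
  which implies \eqref{remove}. If $|F|>\mu/2$, then
  $P(\Omega)\le2n|F|$. Thus \eqref{remove} always holds with $2n$ in
  place of $n+6$, and the coarea formula gives \eqref{trace}.
\end{proof}

We now use the bound on $H$. Put
\[
  \varrho(x)=1+\operatorname{dist}(x,\Omega),\qquad
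  k_\beta(r)=\omega_n\Big(\frac\beta{2\pi}\Big)^{n/2}e^{-\beta r^2/2},
  \qquad d\gamma_\beta=k_\beta(\varrho)\,dx .
\]
In our normalization $k_\beta(|x|)$ is a probability density, so that
$r^nk_\beta(r)\le1$. By Stirling's formula, $k_n(1)\ge1/n$. The
following is the comparison of Heintze and Karcher \cite{HK}.

\begin{lemma}[Distance function]\label{l-dist}
  For every Lipschitz $f\ge0$ with compact support,
  \begin{align}\label{lap}
    -\int\nabla f\cdot\nabla\varrho
    \le\int_\Sigma f+(n-1)\int_{\R^n\setminus\Omega}\frac f\varrho .
  \end{align}
  For a Borel set $U$, the points outside $\overline\Omega$ with a
  nearest point in $\Sigma\cap U$ have $\gamma_\beta$-measure at most
  $\sigma(\Sigma\cap U)/n$. Furthermore, $\gamma_\beta(\R^n)\le\mu$.
\end{lemma}

\begin{proof}
  Nearest points are regular. So, up to a null set, the exterior of
  $\Omega$ is parametrized injectively by $x+t\nu(x)$, with $x$ regular
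  and $t$ between $0$ and the cut distance of $x$. There $\varrho=1+t$,
  and the Jacobian is $j=\prod_i(1+t\kappa_i)$, where $\kappa_i$ are the
  principal curvatures and all factors are positive. By concavity and
  $H\le n-1$,
  \[
    \partial_t\log j=\sum_i\frac{\kappa_i}{1+t\kappa_i}
    \le\frac{n-1}{1+t},\qquad j\le(1+t)^{n-1}.
  \]
  Integration by parts in $t$ gives \eqref{lap}. The measure in the
  second claim is at most
  $n^{-1}\sigma(\Sigma\cap U)\int_{|x|>1}k_\beta(|x|)\,dx$. The last
  claim follows from this, $P(\Omega)\le n\mu$ and
  $\gamma_\beta(\Omega)\le\mu\int_{|x|<1}k_\beta(|x|)\,dx$.
\end{proof}

Next we locate a concentrated portion of $\Omega$. We condition on a
noisy observation of a random point, as in Eldan's stochastic
localization \cite{Eldan}.

\begin{lemma}[Existence of a core]\label{l-core}
  After a translation,
  \begin{align}\label{core}
    \int_\Omega\Big(\frac2{1+|x|^2}\Big)^{\alpha/2}dx\le C,\qquad
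    |\Omega\cap B_{1+C\delta}|\ge e^{-C/\delta^2}.
  \end{align}
\end{lemma}

\begin{proof}
  Let $X$ be uniform in $\Omega$ and $Y=X+u^{-1/2}N$, with
  $1\le u\le n-2$. Let $\pi_y$ be the density of $X$ given $Y=y$, let
  $a_y$ be its mean, and put
  \[
    M_y=\int|x-a_y|^2\pi_y,\qquad h_y=-\int\pi_y\log\pi_y,\qquad
    \bar v_y=\int v\,\pi_y .
  \]
  Then $\EE M_Y=M(u)$, $\EE\bar v_Y=V(\Omega)/\mu\le C\kappa$ and
  $h(u):=\EE h_Y=\log\mu-I(X;Y)$.

  {\em Step 1: a lower bound on $h$.} Let
  $G(r)=\frac12(r^2-1)-(1-r^{2-n})/(n-2)$. Then $G(1)=G'(1)=0$,
  $G'\ge0$ on $[1,\infty)$ and $G''+(n-1)G'/r=n$. Applying \eqref{lap}
  to $fG'(\varrho)$ shows that $\Delta G(\varrho)\le n$ in the sense of
  distributions. Hence $\EE G(\varrho(Y))\le n/(2u)$, and
  \[
    \EE\varrho(Y)^2\le\frac n\beta,\qquad\text{where}\quad
    \frac1\beta:=\frac1u+\frac1{n-2}.
  \]
  By the Gibbs inequality with $f=k_\beta(\varrho)$ and
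  Lemma~\ref{l-dist}, the entropy of $Y$ is at most
  $\frac n2-\log k_\beta(0)+\log\mu$. The entropy of the noise is
  $\frac n2-\log k_u(0)$, and $I(X;Y)$ is the difference of the two
  entropies. Therefore
  \begin{align}\label{hlow}
    h(u)\ge-\frac n2\log\Big(1+\frac u{n-2}\Big)\ge-\frac u2-1 .
  \end{align}

  {\em Step 2: a bound on $M$.} Apply the Gibbs inequality to $\pi_y$
  with $f=K(\cdot-x')\chi_\Omega$, and average over $x'$ with respect to
  $\pi_y$. The mean of $|x-x'|^2$ is $2M_y$, so Jensen's inequality
  gives
  \begin{align}\label{hup}
    h_y\le\log(\bar v_y/\kappa)+\frac\alpha2\log M_y .
  \end{align}
  As $M(1)\le n$, it follows that $h(1)\le C+\frac\alpha2\log n$. By
  \eqref{immse} and \eqref{hlow},
  \[
    (u-1)M(u)\le2\big(h(1)-h(u)\big)\le u+C+\alpha\log n .
  \]
  From now on $u=\delta^{-2}$. Then $M(u)\le1+\delta$ by \eqref{scales}.

  {\em Step 3: choice of the center.} Consider the functions of $y$
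  \[
    Z_1=\frac{\bar v_y}\kappa,\quad
    Z_2=\frac n2(M_y-1)+\log n-h_y,\quad
    Z_3=Z_1+\frac\alpha2(M_y-1)-h_y .
  \]
  They are nonnegative. For $Z_2$ use the Gibbs inequality with
  $f=k_n(|\cdot-a_y|)$, and for $Z_3$ use \eqref{hup}. Their
  expectations are at most $C$, $n\delta$ and $2u$. By Markov's
  inequality there is $y$ with $Z_1\le C$, $Z_2\le4n\delta$ and
  $Z_3\le8u$. Since $\frac s2(M_y-1)=Z_1+Z_2-Z_3-\log n$, we obtain
  \[
    M_y\le1+C\delta,\qquad h_y\ge-Z_3-\alpha/2\ge-9u .
  \]
  Translate so that $a_y=0$. By Jensen's inequality,
  $Z_1\ge\int_\Omega(2/(M_y+|x|^2))^{\alpha/2}dx$. As
  $\alpha\delta\to0$, this proves the first bound in \eqref{core}.

  Let $\theta=u/\delta=n^{2/3}$. The Gibbs inequality gives
  \begin{align}\label{partition}
    \int_\Omega e^{-\theta(|x|^2-1)}dx\ge e^{h_y-\theta(M_y-1)}
    \ge e^{-Cu}.
  \end{align}
  On $B_{1-\delta}$ the integrand is at most $|x|^{-2\theta}$, so this
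  region contributes at most $2e^{-n\delta/2}$. Where
  $|x|^2\ge1+\Lambda\delta$, the integrand is at most
  $e^{-\Lambda u/2}(2/(1+|x|^2))^{\alpha/2}$, so that region contributes
  at most $Ce^{-\Lambda u/2}$. For a large universal $\Lambda$, the
  remaining annulus thus carries at least half of the integral in
  \eqref{partition}. There the integrand is at most $e^{2u}$, and the
  second bound follows.
\end{proof}

\begin{lemma}[Thin sections]\label{l-thin}
  Let $\psi$ be $1$-Lipschitz and $t\in\R$. Suppose that
  $\gamma_\beta(\{t<\psi<t+\delta\})\le C_0$ for all $\beta>0$, where
  $C_0$ is a universal constant. Then
  $\sigma(\Omega\cap\{\psi=r\})\le e^{-cn\delta^2}$ for all $r$ in a
  subset of $(t,t+\delta)$ of positive measure.
\end{lemma}

\begin{proof}
  We first derive a logarithmic Sobolev inequality for
  $\gamma=\gamma_\beta$ when $\beta\le n$; compare \cite{CN} for the
  analogous inequality on Ricci solitons. The Euclidean inequality
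  \cite[Theorem 8.14]{LL} reads, in our normalization,
  \[
    \int\phi^2\log\frac{\phi^2}{\int\phi^2}
    \le\frac2\beta\int|\nabla\phi|^2+(\log k_\beta(0)-n)\int\phi^2 .
  \]
  Take $\phi=f\,k_\beta(\varrho)^{1/2}$ with $f$ bounded and Lipschitz.
  Thanks to the Gaussian decay we may apply \eqref{lap} to
  $f^2\varrho\,k_\beta(\varrho)$, which bounds the cross term in
  $|\nabla\phi|^2$:
  \[
    -2\int f\varrho\,\nabla f\cdot\nabla\varrho\,d\gamma
    \le k_\beta(1)\int_\Sigma f^2
    +\int_{\R^n\setminus\Omega}(n-\beta\varrho^2)f^2d\gamma .
  \]
  The terms of order zero then cancel outside $\Omega$, and inside
  $\Omega$ they have the coefficient $\beta/2-n<0$. Using Jensen's
  inequality on the left side, we arrive at
  \begin{align}\label{lsi}
    \log\frac1{\gamma(\{f\ne0\})}\int f^2d\gamma
    \le\frac2\beta\int|\nabla f|^2d\gamma+k_\beta(1)\int_\Sigma f^2 .
  \end{align}

  Let $\ell=\delta/(2\lceil eC_0\rceil)$, $t_0=\ell/4$ and
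  $\beta=n/(1+t_0)^2$. Then
  \begin{align}\label{kbeta}
    k_\beta(1+t_0)\ge\frac{(1+t_0)^{-n}}n,\qquad
    k_\beta(1)=k_n(1)e^{-nt_0^2(1+O(t_0))}\le e^{-n\ell^2/32}.
  \end{align}
  By the pigeonhole principle there is an interval
  $(r_1-\ell,r_1+\ell)\subset(t,t+\delta)$ such that
  $U_1=\{|\psi-r_1|<\ell\}$ has $\gamma(U_1)\le1/e$. The hypothesis with
  $\beta=n$ gives $|\Omega\cap U_1|\le C_0n$. For
  $1\le j\le n\ell^2/1600$ define
  \[
    \ell_1=\ell,\qquad\ell_{j+1}=\ell_j-5/\sqrt{nj},\qquad
    U_{j+1}=\{|\psi-r_1|<\ell_{j+1}\}.
  \]
  All these widths are at least $3\ell/4$. Suppose that
  $\gamma(U_j)\le e^{-j}$. Let $f$ be a cutoff which equals $1$ on
  $U_{j+1}$ and $0$ outside $U_j$, with $|\nabla f|^2\le nj/25$. Then
  $\int_\Sigma f^2\le4C_0n^2$ by \eqref{trace}, and \eqref{lsi} gives
  \[
    \gamma(U_{j+1})\le\tfrac3{25}e^{-j}+4C_0n^2e^{-n\ell^2/32}
    \le e^{-j-1}.
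  \]
  By induction, $\gamma(\{|\psi-r_1|<3\ell/4\})\le e^{-cn\delta^2}$.

  Let $F=\Omega\cap\{|\psi-r_1|<\ell/2\}$, which we may assume to be
  nonempty. On $F+B_{t_0}$ we have $|\psi-r_1|<3\ell/4$ and
  $\varrho\le1+t_0$. By the Brunn--Minkowski inequality,
  $|F+B_{t_0}|\ge\min\{|F|,1\}(1+t_0)^n$. With \eqref{kbeta} this gives
  $\min\{|F|,1\}\le ne^{-cn\delta^2}$. The coarea formula completes the
  proof.
\end{proof}

We can now prove the main result of this section. We write
$\langle x\rangle=(1+|x|^2)^{1/2}$.

\begin{proposition}[Bounded mass and concentration]\label{p-conc}
  We have $\mu\le C$, and hence $m\le Cm_*$. If the origin is within
  distance $\delta$ of the barycenter of $\Sigma$, then
  $\Omega\subset B_{C\log n}$, and for every $x\in\R^n$ the set
  $Z_x=\{y:\,\big||x-y|-\langle x\rangle\big|>C\delta\}$ satisfies
  \begin{align}\label{conc}
    |\Omega\cap Z_x|+\sigma(\Sigma\cap Z_x)\le e^{-\sqrt n}.
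  \end{align}
\end{proposition}

\begin{proof}
  {\em Step 1: separating the core.} Take the origin of
  Lemma~\ref{l-core}, let $t=1+C\delta$ be the radius in \eqref{core},
  and put $R=t+\delta$. By \eqref{core} and \eqref{trace},
  $|\Omega\cap B_{2R-1+\delta}|\le C$ and
  $\sigma(\Sigma\cap B_{2R-1})\le Cn$. We claim that
  $\gamma_\beta(B_R)\le C$ for all $\beta$. Indeed, $\Omega\cap B_R$
  contributes at most $Ck_\beta(1)\le C$. The points of $B_R$ with
  $\varrho\ge R$ contribute at most $R^nk_\beta(R)\le1$. All other
  points have a nearest point in $B_{2R-1}$, and Lemma~\ref{l-dist}
  applies to them.

  Lemma~\ref{l-thin} with $\psi=|x|$, together with \eqref{cut} and
  \eqref{core}, now gives
  \[
    \kappa(2n)^{-\alpha}e^{-C/\delta^2}\,
    |\Omega\cap B_n\setminus B_R|\le e^{-cn\delta^2}.
  \]
  By \eqref{scales}, $|\Omega\cap B_n\setminus B_R|\le e^{-cn\delta^2}$
  with a smaller $c$.

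  {\em Step 2: there is nothing far from the core.} Let
  $U(r)=|\Omega\cap\{2+r<|x|<n-r\}|$. The isoperimetric inequality and
  \eqref{remove} give $nU^{1-1/n}\le(n+6)U-2U'$ for a.e.\
  $r\in(0,n/4)$. Thus $z=1-(1+6/n)U^{1/n}$ satisfies
  $2z'\ge(1+6/n)z$ as long as $U>0$. By Step 1, $z(0)\ge1/n$. Since
  $z<1$ while $U>0$, we conclude that $U(2\log n)=0$. Applying
  \eqref{cut} on a sphere inside this empty annulus shows that
  $\Omega\subset B_{3\log n}$. Hence
  $\mu\le|\Omega\cap B_R|+1\le C$.

  {\em Step 3: concentration.} Now $\gamma_\beta(\R^n)\le\mu\le C$, so
  Lemma~\ref{l-thin} applies to every $1$-Lipschitz function $\psi$. Let
  $t$ be a median of $\psi$ on $\Omega$. Using the lemma and \eqref{cut}
  as in Step 1, for $\psi$ and for $-\psi$, and then \eqref{trace}, we
  get
  \begin{align}\label{lipconc}
    |\Omega\cap\{|\psi-t|>\delta\}|
    +\sigma(\Sigma\cap\{|\psi-t|>2\delta\})\le e^{-cn\delta^2}.
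  \end{align}
  In particular, the root mean square of $\psi-t$ is $O(\delta)$ both on
  $\Omega$ and on $\Sigma$. Taking $\psi$ linear, we see that the
  barycenters of $\Omega$ and $\Sigma$ are $O(\delta)$ apart.

  Move the origin to the barycenter of $\Omega$. The mean of $|y|^2$
  over $\Omega$ does not increase, so it is at most $1+C\delta$ by Steps
  1 and 2. It is at least $n/(n+2)$, since $\mu\ge1$. So the root mean
  square of $\psi(y)=|x-y|$ on $\Omega$, and hence its median, equals
  $\langle x\rangle+O(\delta)$. Now \eqref{conc} follows from
  \eqref{lipconc}. A further shift of the origin by $O(\delta)$ only
  changes the constants.
\end{proof}

\section{Balls and shells as the minimizers}\label{s-rad}

We keep the assumptions and the normalization of Sec.~\ref{s-non}, and
prove the following.

\begin{proposition}[Radial symmetry]\label{p-rad}
  The set $\Omega$ is a ball, or a shell of ratio at most $1-\delta$.
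\end{proposition}

We first fit a sphere to the outer part of $\Sigma$. Put the origin at
the barycenter of $\Sigma$. Let $\eta$ be the radial cutoff which is $0$
for $|x|\le1-7\delta$, is $1$ for $|x|\ge1-6\delta$, and is affine in
$|x|$ in between. Choose $a\in\R^n$ and $R\in\R$ minimizing
$\int_\Sigma\eta|x-a-R\nu|^2$. We have $\int_\Sigma x=\int_\Sigma\nu=0$
and $\int_\Sigma x\cdot\nu=n\mu$, while
$\sigma(\Sigma\cap\{\eta<1\})\le3ne^{-5n\delta}$ by \eqref{trace}. Hence
$|a|\le\delta$ and $R=n\mu/P(\Omega)+o(1)=1+o(1)$. We move the origin to
$a$. Then $\xi:=x-R\nu$ satisfies
\begin{align}\label{orth}
  \int_\Sigma\eta\,\xi=0,\qquad\int_\Sigma\eta\,\xi\cdot\nu=0 ,
\end{align}
and now $\eta=0$ for $|x|\le1-8\delta$ and $\eta=1$ for
$|x|\ge1-5\delta$. Set
\[
  W=\int_\Sigma\eta^2|\xi|^2,\qquad
  T=\sigma(\Sigma\cap\{1-8\delta\le|x|\le1-5\delta\}),
\]
and $\OO=\{|x|\ge1-10\delta\}$. Our aim is to show that $W=0$.

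\begin{lemma}[Estimates in the outer region]\label{l-outer}
  Let $F=\Omega$, or let $F$ be a subset of a ball $B_r$ with
  $1\le r^n\le C$. Then for $x\in\OO$,
  \begin{align}\label{pot}
    v_F(x)\le C,\qquad|\nabla v_F(x)|\le C\alpha,\qquad
    \int_\Sigma\frac{K(x-y)}{|x-y|^2}\,d\sigma(y)\le Cn .
  \end{align}
  On $\Sigma\cap\OO$ we have $|\II|^2\ge n-C$. Every bounded
  $\phi\in H^1(\Sigma)$ with mean zero and support in $\OO$ satisfies
  \begin{align}\label{stab}
    \int_\Sigma\big(|\nS\phi|^2-|\II|^2\phi^2\big)
    \ge-o(n)\int_\Sigma\phi^2 .
  \end{align}
\end{lemma}

\begin{proof}
  Let $K_0(x)=\kappa(\sqrt2/\langle x\rangle)^\alpha$, which is at most
  $C$ on $\OO$. For $j=0,1,2$ and $y\notin Z_x$ we have
  \[
    K(x-y)|x-y|^{-j}=(1+o(1))K_0(x)\langle x\rangle^{-j}.
  \]
  By \eqref{trace}, the area of $\Sigma$ in any ball of radius $r\le1$
  is at most $3nr^{n-1}$. So the integrals of $|x-y|^{-2\alpha-2j}$ over
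  $\Omega$ and over $\Sigma$ are at most $Cn$. By the Cauchy--Schwarz
  inequality and \eqref{conc}, the set $Z_x$ contributes $o(1)$ to the
  integrals of $K(x-y)|x-y|^{-j}$ over $\Omega$ and $\Sigma$. This
  proves \eqref{pot} for $\Omega$. The same argument works for $B_r$,
  since $|y|\ge1-\delta$ and $|x\cdot y|\le\delta|x|$ hold for all
  $y\in B_r$ outside a set of volume $e^{-cn\delta^2}$. As we have
  bounded the integrals of $K$ and $|\nabla K|$, it covers subsets of
  $B_r$ too.

  By \eqref{EL} and the isoperimetric inequality,
  $\lambda\ge(n-1)\mu^{-1/n}\ge n-C$. Hence $H\ge n-C$ and
  $|\II|^2\ge H^2/(n-1)\ge n-C$ on $\Sigma\cap\OO$.

  The first paragraph also gives
  $\int_\Sigma|K(x-y)-K_0(x)|\,d\sigma(y)=o(n)$ for $x\in\OO$. By
  \eqref{conc} with $x=0$, we have $\int_\Sigma|K_0-\kappa|=o(n)$. Since
  $\phi$ has mean zero, we may replace the kernel in \eqref{second} by
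  the symmetric kernel $K(x-y)-K_0(x)-K_0(y)+\kappa$. By the Schur test,
  its norm on $L^2(\Sigma\cap\OO)$ is $o(n)$. Together with \eqref{pot}
  this gives \eqref{stab}.
\end{proof}

The next lemma controls all of $\Omega$, including its inner part, by
$W$.

\begin{lemma}[Comparison with a shell]\label{l-comp}
  There is $S=B_{R_1}\setminus B_{R_0}$ with $|S|=\mu$,
  $0\le R_0\le1-\delta$ and $1\le R_1^n\le C$, such that
  \begin{align}\label{comp}
    T+V(\chi_\Omega-\chi_S)\le\frac{C\log n}{n\delta^2}\,W .
  \end{align}
\end{lemma}

\begin{proof}
  Let $g(r)=\sigma(\partial B_r\setminus\Omega)$ and
  $D=\int_{1-2\delta}^{1-\delta}g(r)\,dr$. All radii below are chosen
  with $\sigma(\Sigma\cap\partial B_r)=0$.

  {\em Step 1: filling an annulus.} Take $r_0\in(1-10\delta,1-9\delta)$,
  and $r_2\in(1-2\delta,1-\delta)$ with $g(r_2)\le D/\delta$. Let
  $U=B_{r_2}\setminus B_{r_0}$ and $F=U\setminus\Omega$. Shrinking
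  $\Omega\cup F$ to volume $\mu$, we get
  \[
    E(\Omega\cup F)\ge(1+|F|/\mu)^{1-1/n}E(\Omega)
    \ge E(\Omega)+\tfrac34n|F| .
  \]
  By \eqref{pot}, $V(\Omega\cup F)\le V(\Omega)+C|F|$. Therefore
  \[
    g(r_0)+g(r_2)-\sigma(\Sigma\cap U)
    =P(\Omega\cup F)-P(\Omega)\ge\tfrac12n|F| .
  \]
  Let $\zeta=(1-(|x|-r_0)/\delta)_+$. The field $\zeta x/|x|$ has
  divergence at least $-1/\delta$, so the divergence theorem on $F$
  gives $g(r_0)\le\int_{\Sigma\cap U}\zeta+|F|/\delta$. It follows that
  $T+\frac14n|F|\le g(r_2)$. Choose $r_1\in(1-4\delta,1-3\delta)$ with
  $g(r_1)\le|F|/\delta$. Then
  \begin{align}\label{TD}
    T+g(r_1)\le D/\delta .
  \end{align}

  {\em Step 2: the outer part.} Put $\Omega'=\Omega\cup B_{r_1}$ and
  $G=B_{r_1}\setminus\Omega$, and define $R_1^n=|\Omega'|$ and
  $R_0^n=|G|$. Since $R_1\ge1$,
  \begin{align}\label{JD}
    J:=\int_{\Omega'\triangle B_{R_1}}\big||x|-R_1\big|\,dx\ge\delta D .
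  \end{align}
  Following Julin \cite{Julin}, we combine the divergence theorem with
  the inequality $P(\Omega')\ge P(B_{R_1})=\int_{B_{R_1}}(n-1)/|x|$ to
  obtain
  \begin{align*}
    \int_{\partial^*\Omega'}\Big(1-\frac{x\cdot\nu_{\Omega'}}{|x|}\Big)
    &=P(\Omega')-\int_{\Omega'}\frac{n-1}{|x|}\\
    &\ge(n-1)\int_{\Omega'\triangle B_{R_1}}
    \Big|\frac1{|x|}-\frac1{R_1}\Big|\ \ge\ \frac{cn}{\log n}\,J .
  \end{align*}
  The integrand on the left vanishes on $\partial B_{r_1}$. Elsewhere
  $\eta=1$, and the integrand equals
  $\frac12|\nu-x/|x||^2\le2|\xi|^2/R^2$. Hence
  \begin{align}\label{JW}
    J\le C\,W\log n/n .
  \end{align}

  {\em Step 3: the energy comparison.} By the isoperimetric inequality,
  \[
    P(\Omega)=P(\Omega')+P(G)-2g(r_1)\ge P(S)-2g(r_1).
  \]
  Let $f=\chi_\Omega-\chi_S$. Expanding the quadratic form $V$, as in
  \cite{KM}, we have
  \[
    V(\Omega)-V(S)=V(f)+2\int v_S(\chi_{\Omega'}-\chi_{B_{R_1}})
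    +2\int v_S(\chi_{B_{R_0}}-\chi_G).
  \]
  Since $\alpha\le n-2$, the radial function $v_S$ is superharmonic, and
  hence nonincreasing in $|x|$. So the last integral is nonnegative. In
  the other integral we subtract from $v_S$ its value on
  $\partial B_{R_1}$. As $\Omega'\triangle B_{R_1}\subset\OO$, this
  integral is at least $-C\alpha J$ by \eqref{pot}. Now
  $E(\Omega)\le E(S)$ implies $V(f)\le2g(r_1)+C\alpha J$. Together with
  \eqref{TD}--\eqref{JW}, this proves \eqref{comp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-rad}]
  Let $S$ be as in Lemma~\ref{l-comp} and $f=\chi_\Omega-\chi_S$. The
  tangential part $x^\top$ of $x$ coincides with that of $\xi$, so
  $|x^\top|\le|\xi|$.

  {\em Step 1: the gradient of $H$.} Let $\Xi$ be a bounded vector field
  on $\Sigma\cap\OO$. Replace $K$ for a moment by the smooth positive
  definite kernel $\kappa2^{\alpha/2}(|z|^2+t)^{-\alpha/2}$, whose
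  Hessian has operator norm at most $\alpha(\alpha+2)K(z)/|z|^2$. We
  apply the Cauchy--Schwarz inequality for this kernel to $f$ and the
  distribution $\operatorname{div}(\Xi\sigma)$. By the Schur test and
  \eqref{pot}, we get in the limit $t\to0$
  \[
    \Big(\int_{\Sigma\cap\OO}\Xi\cdot\nabla(v-v_S)\Big)^2
    \le C(1+\alpha)^2n\,V(f)\int_{\Sigma\cap\OO}|\Xi|^2 .
  \]
  Since $v_S$ is radial, $|\nS v_S|\le C\alpha|\xi|$ on $\Sigma\cap\OO$.
  Using \eqref{EL} and \eqref{comp}, we conclude that
  \begin{align}\label{gradH}
    \int_\Sigma\eta^2|\nS H|^2\le C\alpha^2W+C(1+\alpha)^2nV(f)
    \le C\delta^{-4}W\log n .
  \end{align}

  {\em Step 2: two uses of stability.} By \eqref{orth} we may apply
  \eqref{stab} to each component of $\eta\xi$. Since $|\II|^2\ge n-C$,
  and $|\xi|\le3$ where $\nabla\eta\ne0$, this gives
  \begin{align}\label{poinc}
    nW\le C\int_\Sigma\eta^2|\nS\xi|^2+C\delta^{-2}T .
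  \end{align}
  Next we use $\eta\phi$, where $\phi=\xi\cdot\nu=x\cdot\nu-R$ is the
  test function of Barbosa and do Carmo \cite{BdC}. For the liquid drop
  this function is also used, together with the field $x-\nu$, in
  \cite{GZ}. On tangent vectors $\nS\xi=\mathrm{Id}-R\II$, and
  \begin{gather*}
    \nS\phi=\II x^\top,\qquad
    \operatorname{div}_\Sigma x^\top=n-1-H(\phi+R),\\
    \Delta_\Sigma\phi=H+x^\top\!\cdot\nS H-|\II|^2(\phi+R).
  \end{gather*}
  These formulas yield the identity
  \[
    |\nS\phi|^2-|\II|^2\phi^2=-|\nS\xi|^2+(R-\phi)\,x^\top\!\cdot\nS H
    +\operatorname{div}_\Sigma\big(\phi\nS\phi+(\nS\xi)x^\top\big).
  \]
  We multiply it by $\eta^2$ and integrate by parts. The left side of
  \eqref{stab} for $\eta\phi$ then equals
  \[
    \int_\Sigma\Big(-\eta^2|\nS\xi|^2
    +\eta^2(R-\phi)\,x^\top\!\cdot\nS H
    -\nS(\eta^2)\cdot(\nS\xi)x^\top+\phi^2|\nS\eta|^2\Big).
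  \]
  By \eqref{orth} and \eqref{stab} it is at least $-o(n)W$. Since
  $|R-\phi|\le C\log n$, Young's inequality and \eqref{gradH} give
  \begin{align}\label{bdc}
    \int_\Sigma\eta^2|\nS\xi|^2
    \le\big(o(n)+C\delta^{-2}(\log n)^{3/2}\big)W+C\delta^{-2}T .
  \end{align}

  {\em Step 3: conclusion.} Recall that $\delta^{-2}=n^{4/9}$. Combining
  \eqref{comp}, \eqref{poinc} and \eqref{bdc}, we get $nW\le o(n)W$.
  Hence $W=0$. Then $V(f)=0$ by \eqref{comp}, and so $\Omega=S$.
\end{proof}

\section{The critical masses and the critical exponent}\label{s-crit}

We return to the original normalization. Let $n$ be large and
$\alpha\le n^{1/5}$. The least energy of mass $m$ among the sets in
Proposition~\ref{p-rad} is $P(B^m)\Phi(\tau(m))$, where
\[
  \Phi(\tau)=\min_{0\le\rho\le1-\delta}(p_\rho+\tau w_\rho).
\]
Here $q=\rho^n\le e^{-n\delta}$, and $A(\rho)\le2^{1+\alpha/2}$ by
\eqref{A3}. So $1-\eps\le w_\rho\le1$ with $\eps:=e^{-n\delta/2}$. Thus
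$\Phi(0)=1$, and all difference quotients of $\Phi$ lie in $[1-\eps,1]$.

\medskip

By \eqref{pw}, $p_\rho-1=(1+o(1))q(1+1/\rho)$ and
$1-w_\rho=q(2A(\rho)+O(1))$. Hence, by \eqref{A3} and \eqref{scales},
\begin{align}\label{Theta}
  \Theta(\alpha,\rho):=\tau_*\frac{1-w_\rho}{p_\rho-1}
  =\frac{4\log2+o(1)}n\,\frac\rho{1+\rho}
  \bigg(\Big(\frac2{1+\rho^2}\Big)^{\alpha/2}+O(1)\bigg).
\end{align}
This function extends continuously by $0$ to $\rho=0$. Put
$\Theta_*(\alpha)=\max_{\rho\le1-\delta}\Theta(\alpha,\rho)$. The value
$\rho=0$ is optimal in $\Phi(\tau)$ if and only if
$\tau\Theta_*\le\tau_*$. It is the only optimal value if and only if
this inequality is strict.

\begin{proof}[Proof of Theorem~\ref{thm-class}]
  At the mass $2^{-\alpha}m_*$ a minimizer exists by
  Lemma~\ref{l-exist}. Since $\Theta_*\le C2^{\alpha/2}/n$ and
  $\tau\le2^{-\alpha/2}\tau_*$ at this mass, Proposition~\ref{p-rad}
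  shows that it is a ball. So balls are the only minimizers for all
  smaller masses. It follows that the conclusion of
  Proposition~\ref{p-rad} holds for every minimizer, and that a
  minimizer of mass $m$ exists if and only if
  \begin{align}\label{attained}
    e(m)=P(B^m)\Phi(\tau(m)).
  \end{align}
  The set of such masses is closed in $(0,\infty)$ and contains
  $(0,m_*)$. By Proposition~\ref{p-conc} it lies in $(0,Cm_*]$.

  We show that it is an interval. Let \eqref{attained} hold at $m$, and
  let $m'<m$. Let $t_im'$ be the masses given by
  Proposition~\ref{p-gen} for $m'$, with $t_1$ the largest fraction, and
  put
  \[
    \Psi(\tau)=\sum_it_i^{1-1/n}\,\Phi\big(t_i^{(s+1)/n}\tau\big)
    -\Phi(\tau).
  \]
  By subadditivity, $\Psi(\tau(m))\ge0$. To get \eqref{attained} at $m'$
  we need $\Psi(\tau(m'))\ge0$. If $\sum t_i^{1+s/n}\le1-\eps$, then
  $\Psi$ is nonincreasing and we are done. Otherwise
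  $t_1^{s/n}>1-\eps$, so that $1-t_1\le2\eps$. The first term of the sum
  is at least $t_1(\Phi(\tau)-(1-t_1^2)\tau)$, and
  $1\le\Phi(\tau)\le1+\tau$. Therefore
  \[
    \Psi(\tau)\ge(1-t_1)^{1-1/n}-(1-t_1)(1+3\tau).
  \]
  This is nonnegative for $\tau=\tau(m')\le C/n$, because
  $(2\eps)^{-1/n}\ge1+\delta/3$.

  So minimizers exist exactly for $m\in(0,m_1]$, with $m_1\ge m_*$.
  Comparison with two equal balls gives
  \begin{align}\label{two}
    \Phi(\tau(m_1))\le2^{1/n}+2^{-s/n}\tau(m_1).
  \end{align}
  Since $\Phi(\tau)\ge1+(1-\eps)\tau$, we get
  $\tau(m_1)\le(1+3\eps)\tau_*$, which implies the upper bound on $m_1$.
  Balls are never minimizers for $m>m_*$, so the remaining assertions
  hold with
  \begin{align}\label{m0def}
    m_0=m_*\min\big\{1,\Theta_*(\alpha)^{-n/(s+1)}\big\}.
  \end{align}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-crit}]
  The range $\alpha\ge n^{1/5}$ is covered by
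  Theorem~\ref{thm-counter}(iii), so let $\alpha\le n^{1/5}$. If
  $\Theta_*\le1$, then $m_0=m_*$ and $\Phi(\tau_*)=1+\tau_*$. The two
  sides of \eqref{two}, viewed as functions of $\tau$, then agree at
  $\tau_*$, and the left side grows faster. Hence $m_1=m_*$. Thus
  \eqref{C} holds if $\Theta_*<1$. If $\Theta_*=1$, it fails only
  because a shell is a second minimizer at $m_*$. If $\Theta_*>1$, then
  Corollary~\ref{c-exist} applies, and $m_0<m_*<m_1$.

  It remains to study $\Theta_*$. By \eqref{Theta}, $\Theta_*<1$ for
  $\alpha\le\log n$. As $\alpha\to\infty$, the maximum of
  $\rho(1+\rho)^{-1}(1+\rho^2)^{-\alpha/2}$ is asymptotic to
  $(e\alpha)^{-1/2}$, and is attained at $\rho\sim\alpha^{-1/2}$. Hence
  \begin{align}\label{Thetastar}
    \Theta_*(\alpha)=(1+o(1))\frac{4\log2}{n\sqrt{e\alpha}}\,
    2^{\alpha/2}\qquad\text{for }\log n\le\alpha\le n^{1/5}.
  \end{align}
  In particular, $\Theta_*>1$ for $\alpha\ge4\log n$.

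  Let $\alpha\in[\log n,4\log n]$. We claim that
  $\partial_\alpha\Theta>0$ wherever $\Theta\ge\frac12$. At such a point
  \eqref{Theta} gives $A(\rho)\ge cn$ and $\log(2/(1+\rho^2))\ge c$. The
  function $\log b(\rho)$ is convex in $\alpha$, so the asymptotics
  \eqref{A3} may be differentiated:
  \[
    \partial_\alpha\log A(\rho)=\frac12\log\frac2{1+\rho^2}+o(1)\ge c .
  \]
  By \eqref{pw},
  \[
    \partial_\alpha w_\rho\le q(1-q)^{-1-s/n}
    \big(-2\partial_\alpha A(\rho)+\rho^s\log(1/\rho)\big)<0 .
  \]
  Since $\tau_*$ increases with $\alpha$ and $p_\rho$ does not depend on
  $\alpha$, the claim follows. Consequently, once $\Theta_*\ge1$, we
  have $\Theta_*>1$ for all larger exponents. By continuity, $\Theta_*$
  equals $1$ at exactly one point $\alpha_c(n)$, is smaller before it
  and is larger after it. Finally, \eqref{alphac} and \eqref{m0} follow
  from \eqref{Thetastar} and \eqref{m0def}, since $\alpha^2/n\to0$.
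\end{proof}

\end{document}
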